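# The continuous Sárközy threshold lies between 1.75 and 1.7501

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kuca, Orponen and Sahlsten proved that a compact planar set of Hausdorff dimension sufficiently close to 2 contains a pair $\{p,\,p+(z,z^2)\}$ with $z\ne0$. They conjectured that dimension greater than $3/2$ suffices. We prove that dimension greater than $1.7501$ suffices, and we construct a compact set of dimension $7/4$ with no such pair. We also find the exact threshold for a union of two parabolas, and for the paraboloid in $\mathbb R^{n+1}$ when $n\ge4$.

## 1. Introduction

For $\lambda>0$, call $K\subset\mathbb R^n\times\mathbb R$ **$\lambda$-free** if it contains no pair $\{p,\ p+(z,\lambda|z|^2)\}$ with $z\in\mathbb R^n\setminus\{0\}$. Put
$$\alpha_n=\sup\{\dim_H K:\ K\subset\mathbb R^{n+1}\text{ is compact and 1-free}\}.$$
Let $\dim_\Pi$ denote Hausdorff dimension in the parabolic metric $\max(|x-x'|,|y-y'|^{1/2})$. A parabolic ball of radius $r\le1$ is covered by $O(r^{-n})$ Euclidean balls of radius $r^2$, so
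$$\dim_\Pi K\ge 2\dim_H K-n. \tag{1}$$

### Previous results

Kuca, Orponen and Sahlsten [KOS] proved
$$3/2\le\alpha_1\le2-\epsilon$$
for a small, unspecified $\epsilon>0$. The lower bound comes from Hölder graphs. They suspected that $\alpha_1=3/2$, and asked whether $\dim_\Pi K>2$ already forces the pattern.

Bruce and Pramanik [BP] extended the upper bound to all curves of finite type, again with a small unspecified $\epsilon$. Greenleaf, Iosevich and Taylor [GIT] showed that if $\dim_HK>3/2$, then the set of values of $y-y'-(x-x')^2$ on $K\times K$ has nonempty interior. This does not produce a prescribed parabola. To my knowledge, the bounds of [KOS] were the best known for $\alpha_1$.

### New results

**Theorem 1.** We have $1.75\le\alpha_1\le1.7501$. More precisely:

(a) If $K\subset\mathbb R^2$ is compact and $\dim_HK>1.7501$, or more generally $\dim_\Pi K>2.5002$, then $K$ contains a pair $\{p,\,p+(z,z^2)\}$ with $z\neq0$.

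(b) There is a compact set $K\subset\mathbb R^2$ with $\dim_HK=7/4$ and $\dim_\Pi K=5/2$ that contains no such pair.

Thus the main theorem of [KOS] holds for every $\epsilon<0.2499$ and fails for $\epsilon=0.25$. Their conjecture is false, and their question has a negative answer. I expect that $\alpha_1=7/4$, but I do not close the remaining gap of $10^{-4}$. The gap disappears when a second parabola is allowed, and also in high dimensions.

**Theorem 2.** The largest Hausdorff dimension of a compact set in $\mathbb R^2$ that is both 1-free and 2-free is exactly $7/4$. The largest parabolic dimension of such a set is exactly $5/2$.

**Theorem 3.** For $n\ge4$ we have $\alpha_n=n$. For $n=2,3$,
$$1+\tfrac{3n}4\le\alpha_n\le1+\tfrac{3n}4+0.0005 .$$

### Methods

The upper bounds do not use the spectral gap argument of [KOS]. We put the homogeneous weight $|z|^{2a-n}$ on the whole paraboloid and show that, for suitable $a$, its Fourier transform has positive real part. This is a version, for singular measures, of the positivity method of Delsarte [D] and of Kamae and Mendès France [KM].

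The lower bounds start from the trace-zero construction in totally real number fields. Pohoata [P] introduced it for the minimal distance problem, building on [HPVZ]. We replace each point of that finite configuration by a vertical stack of parabolic boxes and iterate. A generic perturbation and Falconer's theorem [F] then give the Euclidean dimension.

## 2. A positivity criterion

Fix numbers $0<a\le b$ with $a+b=n/2$. For $\tau>0$ define
$$G(\tau)=\frac{\tau^a}{\Gamma(a)}\int_0^1\cos\Big(\tau u-\frac{\pi a}2\Big)\,u^{a-1}(1-u)^{b-1}\,du. \tag{2}$$

**Proposition 4.** Let $\Lambda\subset(0,\infty)$ be finite, and suppose that
$$\sum_{\lambda\in\Lambda}G(\tau/\lambda)>0\quad\text{for almost every }\tau>0.$$
If a compact set $K\subset\mathbb R^{n+1}$ is $\lambda$-free for every $\lambda\in\Lambda$, then
$$\dim_\Pi K\le n+2-2a\qquad\text{and}\qquad\dim_HK\le n+1-a .$$

We write $\widehat\mu(\xi,\eta)=\int e^{-i(\xi\cdot x+\eta y)}\,d\mu(x,y)$ and use principal branches of complex powers. For $\rho>0$, let
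$$m_\rho(\xi,\eta)=\pi^{-n/2}\int_{\mathbb R^n}e^{-\rho|z|^2}e^{-i(\xi\cdot z+\eta|z|^2)}\,dz=(\rho+i\eta)^{-n/2}\exp\Big(-\frac{|\xi|^2}{4(\rho+i\eta)}\Big).$$

**Lemma 5.** For $\xi\ne0$ and $\eta\ne0$,
$$\int_0^\infty\rho^{b-1}|m_\rho(\xi,\eta)|\,d\rho\lesssim(|\xi|^2+|\eta|)^{-a}, \tag{3}$$
$$\operatorname{Re}\int_0^\infty\rho^{b-1}m_\rho(\xi,\eta)\,d\rho=4^a\,\Gamma(a)\,|\xi|^{-2a}\,G\Big(\frac{|\xi|^2}{4|\eta|}\Big). \tag{4}$$

*Proof.* Changing the sign of $\eta$ conjugates $m_\rho$, so assume $\eta>0$.

For $\rho\ge\eta$ we have $|m_\rho|\le\rho^{-a-b}e^{-|\xi|^2/(8\rho)}$. This range contributes $\lesssim\min(\eta^{-a},|\xi|^{-2a})$ to (3).

For $\rho\le\eta$ we have $|m_\rho|\le\eta^{-a-b}e^{-\rho|\xi|^2/(8\eta^2)}$. Since $b\ge a$, this range contributes
$$\lesssim\eta^{-a}\min(1,\eta/|\xi|^2)^b\le\min(\eta^{-a},|\xi|^{-2a}).$$
This proves (3).

For $w>0$ and integers $k\ge0$, the beta integral gives
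$$\int_0^\infty\rho^{b-1}(\rho+w)^{-a-b-k}\,d\rho=w^{-a-k}\int_0^1u^{a+k-1}(1-u)^{b-1}\,du.$$
By analytic continuation this also holds at $w=i\eta$. Expand the exponential in $m_\rho$ and integrate term by term, which is legitimate because $|\rho+i\eta|\ge\eta$. With $\tau=|\xi|^2/(4\eta)$ we get
$$\int_0^\infty\rho^{b-1}m_\rho\,d\rho=\eta^{-a}e^{-i\pi a/2}\int_0^1e^{i\tau u}u^{a-1}(1-u)^{b-1}\,du .$$
Taking real parts gives (4). ∎

**Lemma 6.** Let $\mu$ be a probability measure on a compact $\lambda$-free set $K$, and suppose that
$$\int|\widehat\mu(\xi,\eta)|^2(|\xi|^2+|\eta|)^{-a}\,d\xi\,d\eta<\infty. \tag{5}$$
Then the following integral converges absolutely and vanishes:
$$\int|\widehat\mu(\xi,\eta)|^2\,|\xi|^{-2a}\,G\Big(\frac{|\xi|^2}{4\lambda|\eta|}\Big)\,d\xi\,d\eta=0. \tag{6}$$

*Proof.* By (3), (5) and Tonelli's theorem, the integral
$$I(\rho)=\int|\widehat\mu(\xi,\eta)|^2\,m_\rho(\xi,\lambda\eta)\,d\xi\,d\eta$$
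converges absolutely for $\rho$ in a set $\Omega\subset(0,\infty)$ of full measure, and
$$\int_0^\infty\rho^{b-1}|I(\rho)|\,d\rho<\infty. \tag{7}$$
We show that $I$ is constant on $\Omega$.

Let $\nu$ be the image of $\mu\times\mu$ under $(p,p')\mapsto p-p'$. It is supported on $K-K$, and $\widehat\nu=|\widehat\mu|^2$. Let $\phi\in C_c^\infty(\mathbb R^{n+1})$ be even and nonnegative with integral 1, and let $\phi_\varepsilon=\varepsilon^{-n-1}\phi(\cdot/\varepsilon)$. Put
$$g_\varepsilon(z)=(\nu*\phi_\varepsilon)(z,\lambda|z|^2)\ge0,\qquad I_\varepsilon(\rho)=\int g_\varepsilon(z)e^{-\rho|z|^2}\,dz .$$
Fourier inversion gives, for a constant $c_n>0$,
$$I_\varepsilon(\rho)=c_n\int|\widehat\mu(\xi,\eta)|^2\,\widehat\phi(\varepsilon\xi,\varepsilon\eta)\,m_\rho(\xi,\lambda\eta)\,d\xi\,d\eta.$$
By dominated convergence, $I_\varepsilon(\rho)\to c_nI(\rho)$ as $\varepsilon\to0$, for each $\rho\in\Omega$.

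The compact set $K-K$ meets the paraboloid $\{(z,\lambda|z|^2)\}$ only at the origin. Hence $g_\varepsilon$ is supported in a ball $|z|\le r_\varepsilon$ with $r_\varepsilon\to0$. For $\rho<\rho'$ it follows that
$$e^{-(\rho'-\rho)r_\varepsilon^2}I_\varepsilon(\rho)\le I_\varepsilon(\rho')\le I_\varepsilon(\rho).$$
Letting $\varepsilon\to0$ shows that $I$ is constant on $\Omega$. By (7), the constant is 0.

Therefore $\int_0^\infty\rho^{b-1}I(\rho)\,d\rho=0$. Fubini's theorem, justified by (3) and (5), together with (4) gives (6). ∎

*Proof of Proposition 4.* Suppose that $\dim_\Pi K>s>n+2-2a$. By Frostman's lemma for compact metric spaces [M, Theorem 8.17], $K$ carries a probability measure $\mu$ that gives mass $O(r^s)$ to every parabolic ball of radius $r$. For $R\ge1$,
$$\int|\widehat\mu|^2e^{-|\xi|^2/R^2-\eta^2/R^4}\,d\xi\,d\eta=cR^{n+2}\iint e^{-(R^2|x-x'|^2+R^4|y-y'|^2)/4}\,d\mu\,d\mu\lesssim R^{n+2-s}.$$
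So the shell $|\xi|^2+|\eta|\sim R^2$ contributes $O(R^{n+2-s-2a})$ to the integral in (5). This is summable over dyadic $R\ge1$. Near the origin the integral converges because $2a<n+2$. Thus (5) holds.

Now sum (6) over $\lambda\in\Lambda$. The positivity hypothesis forces $\widehat\mu=0$ almost everywhere. This is impossible, since $\widehat\mu$ is continuous and $\widehat\mu(0)=1$. Hence $\dim_\Pi K\le n+2-2a$, and the bound on $\dim_HK$ follows from (1). ∎

## 3. The upper bounds

### 3.1. The case $n\ge4$

Take $a=1$ and $b=n/2-1\ge1$. If $n=4$, then $G(\tau)=1-\cos\tau$. If $n>4$, integration by parts gives
$$G(\tau)=(b-1)\int_0^1(1-\cos\tau u)(1-u)^{b-2}\,du.$$
In both cases $G>0$ almost everywhere, so Proposition 4 gives $\alpha_n\le n$. The set $[0,1]^n\times\{0\}$ is 1-free, so $\alpha_n=n$.

### 3.2. A lower bound for $G$ when $n\le3$

For the rest of this section, let $n\le3$ and
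$$a=\frac n4-\frac\gamma2,\qquad b=\frac n4+\frac\gamma2,\qquad 0\le\gamma\le10^{-3}.$$
Let $V_t$ denote a gamma random variable with density $v^{t-1}e^{-v}/\Gamma(t)$, and set $V_0=0$. Recall that $\mathbb Ee^{iwV_t}=(1-iw)^{-t}$, and that the parameters of independent gamma variables add under summation. Using four independent gamma variables, put
$$X=V_aV_{1-b},\qquad Y=(V_a+V_\gamma)(V_{1-b}+V'_\gamma).$$
The two factors of $Y$ have parameters $b$ and $1-a$. Define
$$A(\tau)=\mathbb Ee^{iX/\tau}=\mathbb E(1-iV_a/\tau)^{b-1},\qquad B(\tau)=\mathbb Ee^{iY/\tau}=\mathbb E(1-iV_b/\tau)^{a-1},$$
and write $A=C+iS$ with $C,S$ real. For $v>0$ the argument of $(1-iv)^{b-1}$ lies in $(0,\pi/2)$. Hence $C>0$ and $S>0$. Finally, with $\psi=\Gamma'/\Gamma$, put
$$\theta=\tau-\frac{\pi n}4,\qquad L=\log\tau-\psi(b),\qquad q=\frac{\Gamma(a)}{\Gamma(b)}\tau^\gamma,$$
$$E=C(1+\cos\theta)+S\sin\theta .$$

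**Lemma 7.** For all $\tau>0$,
$$q\,G(\tau)\ge\gamma\Big(LC-\frac1\tau\Big)+E\qquad\text{and}\qquad E\ge-\frac{S^2}{2C}. \tag{8}$$
If $\gamma=0$, then $G=E$.

*Proof.* The function $e^{i\tau u}u^{a-1}(1-u)^{b-1}$ is holomorphic in the half-strip $0<\operatorname{Re}u<1$, $\operatorname{Im}u>0$. It decays exponentially there, and its singularities at the two corners are integrable. Moving the contour from $[0,1]$ to the rays $u=iv$ and $u=1+iv$ gives
$$\int_0^1e^{i\tau u}u^{a-1}(1-u)^{b-1}du=e^{i\pi a/2}\,\Gamma(a)\tau^{-a}A+e^{i\tau-i\pi b/2}\,\Gamma(b)\tau^{-b}\,\overline B .$$
Hence
$$qG=qC+\operatorname{Re}(e^{i\theta}\overline B)=(q-1)C+E+\operatorname{Re}\big(e^{i\theta}(\overline B-\overline A)\big).$$
If $\gamma=0$, then $q=1$ and $A=B$, so $G=E$. In general $Y\ge X$, and therefore
$$|B-A|\le\frac{\mathbb E(Y-X)}\tau=\frac{b(1-a)-a(1-b)}\tau=\frac\gamma\tau .$$
Since $\psi$ is increasing, $q-1\ge\log q=\gamma\log\tau-\int_a^b\psi\ge\gamma L$. This proves the first inequality. For the second, $E\ge C-\sqrt{C^2+S^2}\ge-S^2/(2C)$. ∎

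The moments of $X$ are
$$M_k=\mathbb EX^k=\prod_{j=0}^{k-1}(a+j)(1-b+j).$$
Since $a+(1-b)\le1$, we have $M_1\le1/4$ and $M_2\le9/16$. Consequently
$$S\le\frac{M_1}\tau\le\frac1{4\tau},\qquad C\ge1-\frac{M_2}{2\tau^2}\ge1-\frac9{32\tau^2}. \tag{9}$$
We also use the classical values
$$\psi(\tfrac14)=-\gamma_{\rm Euler}-\tfrac\pi2-3\log2=-4.2274\ldots,\qquad\psi(\tfrac34)=\psi(\tfrac14)+\pi=-1.0858\ldots,$$
and the bound $\psi'(x)=\sum_{k\ge0}(x+k)^{-2}<18$ for $x\ge1/4$. In particular, $\psi(b)<-1$ in all our cases.

**Lemma 8.** $G(\tau)>0$ for $0<\tau<\tau_0:=\pi+\pi n/4$.

*Proof.* If $\tau\le\pi(1+a)/2$, the integrand in (2) is positive. If $\pi(1+a)/2<\tau<\tau_0$, then $0<\theta<\pi$, so $E>0$. In this range $\tau>3/2$, so $L>1$, $C>7/8$ and $1/\tau<2/3$. Now apply (8). ∎

### 3.3. Proof of Theorem 1(a)

Take $n=1$ and $\gamma=0.0002$, so that $a=0.2499$ and $1-b=0.7499$. By Proposition 4 with $\Lambda=\{1\}$ and Lemma 8, it suffices to prove that $G(\tau)>0$ for $\tau\ge5\pi/4$. In this range
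$$w:=1/\tau<0.255,\qquad L>1.367+4.225>5.59 .$$
The product formula for the moments gives
$$M_1<0.1875,\qquad M_2<0.41,\qquad M_3>2.53,\qquad M_4<31 .$$
By (9), $C>1-0.205\cdot0.255^2>0.986$.

To bound $S$ we use
$$\sin x\le x-\frac{x^3}6+\frac{x^4}{32}\qquad(x\ge0).$$
For $x\le15/4$ this follows from $\sin x\le x-x^3/6+x^5/120$. For $x\ge15/4$ the function $1-x^2/6+x^3/32$ is increasing and exceeds $0.3$, so the right side exceeds 1. Taking $x=wX$ and then expectations, we obtain
$$S\le0.1875\,w-\frac{2.53}6w^3+\frac{31}{32}w^4 .$$
This polynomial is increasing on $[0,0.255]$, because $1.265\,w^2<0.1875$ there. Therefore
$$S<0.04782-0.00699+0.00410<0.045 .$$
It follows that
$$\frac{S^2}{2C}<\frac{0.045^2}{2\cdot0.986}<0.00103,$$
whereas
$$\gamma(LC-w)>0.0002\,(5.59\cdot0.986-0.255)>0.00105 .$$
By (8), $G(\tau)>0$. Proposition 4 now shows that every compact 1-free planar set satisfies $\dim_\Pi K\le3-2a=2.5002$ and $\dim_HK\le2-a=1.7501$. ∎

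**Remark.** One cannot take $\gamma=0$ in this proof. In that case $G=C(1+\cos\theta)+S\sin\theta$ with $S>0$, which is negative when $\theta$ is slightly larger than $\pi$. These shallow negative values are the only source of the gap in Theorem 1.

### 3.4. The upper bound in Theorem 3 for $n=2,3$

Take $\gamma=10^{-3}$. For $\tau\ge\tau_0>4.7$ we have $L>2.5$, and (9) gives $S<0.054$ and $C>0.98$. Thus
$$\frac{S^2}{2C}<0.0015<0.002<\gamma\Big(LC-\frac1\tau\Big).$$
By (8) and Lemma 8, $G>0$ everywhere. Proposition 4 gives $\alpha_n\le n+1-a=1+3n/4+0.0005$. ∎

### 3.5. The upper bounds in Theorem 2

Take $n=1$, $\gamma=0$ and $\Lambda=\{1,2\}$. It suffices to show that $G(\tau)+G(2\tau)>0$ for every $\tau>0$. If $2\tau<\tau_0$, this follows from Lemma 8.

Otherwise $\tau\ge5\pi/8>1.9$. At both $\tau$ and $2\tau$, (9) gives $S<0.14$ and $C>0.9$, so $G=E>-0.011$ at both points.

We have $\theta(2\tau)-2\theta(\tau)=\pi/4$, which is at distance $3\pi/4$ from $\pi+2\pi\mathbb Z$. Hence at least one of $\theta(\tau)$ and $\theta(2\tau)$ is at distance at least $\pi/4$ from $\pi+2\pi\mathbb Z$. At the corresponding point,
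$$G>0.9\,(1-1/\sqrt2)-0.14>0.12.$$
So the sum is positive. Proposition 4 with $a=1/4$ gives $\dim_\Pi K\le5/2$ and $\dim_HK\le7/4$. ∎

## 4. The construction

The next result gives Theorem 1(b) and the remaining lower bounds in Theorems 2 and 3.

**Proposition 9.** For $n\in\{1,2,3\}$ there is a compact set $K\subset\mathbb R^{n+1}$ that is both 1-free and 2-free, with
$$\dim_HK=1+\frac{3n}4,\qquad\dim_\Pi K=2+\frac n2 .$$

Write $Q_\lambda(x,y)=y-\lambda|x|^2$. Throughout this section, $\lambda$ ranges over $\{1,2\}$.

### 4.1. A finite configuration

The following lemma is Pohoata's trace-zero argument [P, §§3–4], applied to the forms $Q_\lambda$.

**Lemma 10.** Let $t<1+n/2$. For every sufficiently small $\delta>0$ there is a finite set $P\subset[-1,1]^{n+1}$ with $\#P\ge\delta^{-t}$ such that
$$|Q_\lambda(p-p')|\ge\delta\qquad\text{for all distinct }p,p'\in P .$$

*Proof.* Choose a totally real number field $F\subset\mathbb R$ whose degree $d\ge2$ satisfies $t<1+n/2-1/d$. For instance, take $F=\mathbb Q(\cos(2\pi/\ell))$ with $\ell$ a large prime. Let $\mathcal O$ be its ring of integers, and let $\sigma_1=\mathrm{id},\sigma_2,\dots,\sigma_d$ be its real embeddings. Define $R$ by $\delta=(10n)^{1-d}R^{-2d}$, and put
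$$\mathcal U=\{u\in\mathcal O:\max_i|\sigma_iu|\le R\},\qquad\mathcal V=\{v\in\mathcal O:\operatorname{Tr}v=0,\ \max_i|\sigma_iv|\le R^2\}.$$
The map $(\sigma_1,\dots,\sigma_d)$ embeds $\mathcal O$ as a lattice of rank $d$ in $\mathbb R^d$. The elements of trace zero form a sublattice of rank $d-1$. Hence $\#\mathcal U\gtrsim_FR^d$ and $\#\mathcal V\gtrsim_FR^{2d-2}$. The set
$$P=\{(u/R,\ v/R^2):u\in\mathcal U^n,\ v\in\mathcal V\}$$
therefore has $\gtrsim_F\delta^{-(1+n/2-1/d)}$ points. This is at least $\delta^{-t}$ when $\delta$ is small.

For $(u,v)\ne(u',v')$, consider
$$\omega=v-v'-\lambda\sum_{k=1}^n(u_k-u_k')^2\in\mathcal O.$$
If $u=u'$, then $\omega=v-v'\ne0$. If $u\ne u'$, then
$$\operatorname{Tr}\omega=-\lambda\sum_{i,k}\big(\sigma_i(u_k-u_k')\big)^2<0,$$
so again $\omega\neq0$. The norm of $\omega$ is thus a nonzero integer. Each conjugate of $\omega$ has modulus at most $(2+8n)R^2\le10nR^2$, so $|\omega|\ge(10nR^2)^{1-d}$. For the corresponding points of $P$ we get $|Q_\lambda(p-p')|=|\omega|/R^2\ge\delta$. ∎

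### 4.2. Self-affine sets

We use Falconer's theorem [F]. Let $D_1,\dots,D_N$ be invertible linear maps of $\mathbb R^m$ of norm less than $1/3$. Then, for Lebesgue-almost every $(c_1,\dots,c_N)\in(\mathbb R^m)^N$, the attractor of the maps $p\mapsto D_ip+c_i$ has Hausdorff dimension equal to the smaller of $m$ and the affinity dimension.

We need only the case in which every $D_i$ is the parabolic dilation
$$\Delta_r(x,y)=(rx,r^2y)$$
of $\mathbb R^{n+1}$, with $r<1/3$. For $n\le\alpha\le n+1$ its singular value function is $r^{2\alpha-n}$. If $N=r^{-s'}$ with $n<s'<n+2$, the affinity dimension is the solution of $Nr^{2\alpha-n}=1$. So almost every attractor has dimension
$$(n+s')/2. \tag{10}$$

**Lemma 11.** Let $n<s<2+n/2$. There is a compact set $K_s\subset W:=[-2,2]^{n+1}$ that is both 1-free and 2-free, with
$$\dim_HK_s\ge\frac{n+s}2,\qquad\dim_\Pi K_s\le2+\frac n2 .$$

*Proof.* Choose $t$ with $s-1<t<1+n/2$. Let $r>0$ be small, and take $P$ from Lemma 10 with $\delta=100nr$. Consider the centres
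$$p+(0,\,40njr^2),\qquad p\in P,\quad j\in\mathbb Z,\quad0\le j\le\frac1{40nr}.$$
There are $\gtrsim r^{-t-1}$ pairs $(p,j)$. For small $r$ we may therefore select $N=\lceil r^{-s}\rceil$ of them, and then $N=r^{-s'}$ with $s\le s'\le2+n/2$. Call the selected centres $c_1,\dots,c_N$, and put $T_i=\Delta_r+c_i$. We claim that, for small $r$,
$$T_iW\subset\operatorname{int}W\ \text{ for all } i,\qquad Q_\lambda\ne0\ \text{ on }\ T_iW-T_kW\ \text{ for all } i\ne k. \tag{11}$$
The inclusion is clear. For the second assertion, let $(x,y)\in T_iW-T_kW$.

- Suppose $c_i$ and $c_k$ come from the same $p\in P$. Then
$$|y|\ge(40n-4)r^2>32nr^2\ge\lambda|x|^2 .$$
- Suppose they come from distinct $p,p'\in P$. Then each coordinate of $(x,y)$ is within $4r$ of the corresponding coordinate of $p-p'\in[-2,2]^{n+1}$. Hence
$$|Q_\lambda(x,y)-Q_\lambda(p-p')|\le4r+2n(16r+16r^2)<\delta .$$

In both cases $Q_\lambda(x,y)\ne0$, which proves (11).

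By compactness, (11) persists under small changes of $c_1,\dots,c_N$. By Falconer's theorem we may therefore perturb the centres so that (11) still holds and the attractor $K_s\subset W$ has the dimension (10). For every $m$, the set $K_s$ is covered by $N^m$ boxes of parabolic diameter $O(r^m)$. Hence $\dim_\Pi K_s\le s'\le 2+n/2$.

Finally, let $p,p'\in K_s$ be distinct. Choose a symbolic address for each, and let $m\ge0$ be the length of their common prefix. Then $p-p'=\Delta_r^m h$ for some $h\in T_iW-T_kW$ with $i\ne k$. By (11),
$$Q_\lambda(p-p')=r^{2m}Q_\lambda(h)\ne0.$$
So $K_s$ is $\lambda$-free. ∎

### 4.3. Proof of Proposition 9

Since $n\le3$, we have $n<2+n/2$. Choose $s_j>n$ increasing strictly to $2+n/2$, and define $\varepsilon_j>0$ by $\varepsilon_j^2=2^{-j}/(100n)$. Put
$$K=\{0\}\cup\bigcup_{j\ge1}\big((0,2^{-j})+\Delta_{\varepsilon_j}K_{s_j}\big).$$
This set is compact, and each of its pieces is 1-free and 2-free. Let $(x,y)$ be the difference between a point of the $j$-th piece and either the origin or a point of a later piece. Then
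$$|y|\ge2^{-j-1}-4\varepsilon_j^2=(50n-4)\varepsilon_j^2>32n\varepsilon_j^2\ge2|x|^2 .$$
So $K$ itself is 1-free and 2-free.

By Lemma 11 and the countable stability of Hausdorff dimension,
$$\dim_HK\ge1+\frac{3n}4,\qquad\dim_\Pi K\le2+\frac n2.$$
By (1), both are equalities. This proves Proposition 9 and completes the proofs of Theorems 1–3. ∎
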